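# Pure subrings of regular rings in mixed characteristic: klt boundaries and finitely generated class groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R$ be a local ring that is a cyclically pure subring of a regular ring $S$. We prove that $R$ is of klt type in mixed characteristic, provided it is excellent and has a dualizing complex. No $\mathbb Q$-Gorenstein hypothesis is needed, and there is no restriction on the dimension or the residue characteristic. In every characteristic, we also prove that the divisor class group of $R$ is finitely generated of rank at most $\dim S-\dim R$, and that $\operatorname{Spec}R$ has a small $\mathbb Q$-factorialization.

## 1. Introduction

A ring map $R\to S$ is *cyclically pure* if $IS\cap R=I$ for every ideal $I$ of $R$. Schoutens [Sc] proved asymptotic forms of five homological conjectures in mixed characteristic. His Asymptotic Hochster–Roberts Theorem concerns a cyclically pure map $R\to S$ of local algebras essentially of finite type over a discrete valuation ring, with $S$ regular. It says that $R$ is Cohen–Macaulay if the residue characteristic is large in terms of the complexity of the map. This is the theorem we strengthen.

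### Best previously known results

The asymptotic restriction has since been removed from all five statements, by André [A1, A2] and Heitmann–Ma [HM]. For a pure local subring $R$ of a regular ring, the following is known.

* **Mixed characteristic.** The ring $R$ is Cohen–Macaulay and pseudo-rational [HM, A2]. *If $R$ is $\mathbb Q$-Gorenstein*, the work of Ma–Schwede [MS] and Bhatt et al. [B+] shows that it is klt.
* **Equal characteristic.** In characteristic zero, $R$ is of klt type without the $\mathbb Q$-Gorenstein hypothesis. This is due to Zhuang [Z], and to Lyu [Z, Appendix] for excellent rings with dualizing complexes. Ajit–Apsley [AA] recently gave another proof over $\mathbb C$. For $F$-finite rings of characteristic $p$, the conclusion follows from Schwede–Smith [SS]. These proofs use resolution of singularities or Frobenius to produce the boundary.
* **Divisors.** Zhuang [Z, Lemma 2.7] shows in any characteristic that $\bigoplus_{n\ge0}R(nD)$ is finitely generated for each Weil divisor $D$. The *torsion subgroup* of $\operatorname{Cl}(R)$ is known to be finite for strongly $F$-regular rings [P] and BCM-regular rings [CLMST]. For class groups and Cox rings of complex klt singularities, see [BM].

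### New results

Let $R$ be an excellent normal local domain with a dualizing complex, and let $\Delta\ge0$ be a $\mathbb Q$-divisor.

* The pair $(R,\Delta)$ is *klt* if $K_R+\Delta$ is $\mathbb Q$-Cartier and, for every proper birational $f\colon Y\to\operatorname{Spec}R$ with $Y$ normal, all coefficients of $K_Y-f^*(K_R+\Delta)$ exceed $-1$. If such a $\Delta$ exists, $R$ is *of klt type*.
* In residue characteristic $p>0$, the pair is *$+$-regular* if $R\to R'(\lfloor\pi^*\Delta\rfloor)$ splits over $R$ for every finite surjective $\pi\colon\operatorname{Spec}R'\to\operatorname{Spec}R$ with $R'$ a normal domain [B+, §6].

**Theorem A.** *Let $R$ be an excellent local ring with a dualizing complex and residue characteristic $p>0$. Let $R\to S$ be cyclically pure, with $S$ regular. Then there is a $\mathbb Q$-divisor $\Delta\ge0$ such that $K_R+\Delta\sim_{\mathbb Q}0$ and $(R,\Delta)$ is $+$-regular. In particular, $R$ is of klt type.*

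*If $S$ is local, $0\ne c\in R$, and $\lambda\in\mathbb Q_{\ge0}$ satisfies $\lambda\operatorname{ord}_S(c)<1$, then one can take $\Delta\ge\lambda\operatorname{div}(c)$.*

Here $\operatorname{ord}_S$ is the order with respect to the maximal ideal. Theorem A applies to all the rings in Schoutens's theorem, for every $p$. Together with [Z, Theorem A.1], it shows that pure local subrings of regular rings, if excellent with dualizing complex, are of klt type in every characteristic.

The second theorem needs no assumption on the characteristic or on excellence.

**Theorem B.** *Let $R$ be a local ring and let $R\to S$ be cyclically pure, where $S$ is Noetherian and locally factorial (for example, regular). Then $R$ is a Noetherian normal domain, and the following hold.*

1. *The group $\operatorname{Cl}(R)$ is finitely generated.*
2. *If $R$ is universally catenary, which is automatic when $S$ is regular, then*
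$$\operatorname{rank}\operatorname{Cl}(R)\le\dim S-\dim R.$$
3. *For all Weil divisors $D_1,\dots,D_n$, the $R$-algebra $\bigoplus_{a\in\mathbb Z^n}R(\sum a_iD_i)$ is finitely generated. It is Cohen–Macaulay if $S$ is regular. The same holds with $\mathbb N^n$ in place of $\mathbb Z^n$.*
4. *There is a small projective birational map $X\to\operatorname{Spec}R$ with $X$ normal and $\mathbb Q$-factorial.*

For example, if $S$ is regular and $\dim S=\dim R$, then $\operatorname{Cl}(R)$ is finite, even when $R\to S$ is not finite.

The bound in (2) is sharp. Let $V$ be a discrete valuation ring, and localize the split inclusion
$$V[x_iy_j]\subset V[x_1,x_2,x_3,y_1,y_2]$$
at the homogeneous maximal ideal of the subring. Then $\operatorname{Cl}(R)=\mathbb Z$ and $\dim S-\dim R=1$. This $R$ is not $\mathbb Q$-Gorenstein, so one cannot always take $\Delta=0$ in Theorem A.

To my knowledge, Theorem A is new in mixed characteristic, and parts (1), (2) and (4) of Theorem B are new in this generality. Part (3) is a multigraded form of Zhuang's lemma. Theorem A is deduced from a general criterion for the existence of a boundary (Theorem 6.1), which also applies to some singular targets $S$ (Corollary 7.2).

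## 2. Conventions and quoted results

For a Noetherian normal domain $R$ and a Weil divisor $D$, put
$$R(D)=\{r\in\operatorname{Frac}(R)^\times:\operatorname{div}r+D\ge0\}\cup\{0\}.$$
We write $R^+$ and $X^+$ for absolute integral closures.

A map of modules is *pure* if it stays injective after tensoring with any module. Composites and filtered colimits of pure maps are pure. If $g\circ f$ is pure, so is $f$. A pure ring map $A\to B$ is cyclically pure, and it induces injections $H^i_I(A)\to H^i_I(B)$ when $A$ is Noetherian. A cyclically pure subring of a Noetherian ring is Noetherian.

We use the following published results.

**(Q1)** If $R$ is Noetherian and $R\to M$ is a pure map of modules, then $R$ is a direct summand of each finitely generated submodule of $M$ containing it [HR, Corollary 5.3].

**(Q2)** Let $R$ be Noetherian local, let $E$ be the injective hull of its residue field, and let $\eta$ generate the socle of $E$. The map $R\to M$, $1\mapsto z$, is pure if and only if $\eta\otimes z\ne0$ in $E\otimes_RM$ [HH2, Lemma 2.1].

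**(Q3)** A cyclically pure ring map from a Noetherian normal domain is pure [Ho].

**(Q4)** Every complete Noetherian local domain has a balanced big Cohen–Macaulay algebra [HH1, HH2, A1]. Over a regular local ring, such an algebra is faithfully flat [HH1, 6.7].

**(Q5)** Pure subrings of regular rings are Cohen–Macaulay [HM, A2].

**(Q6)** Let $(R,\mathfrak m)$ be an excellent local domain of dimension $d$ and residue characteristic $p>0$. Let $Y\to\operatorname{Spec}R$ be projective, surjective and generically finite, with $Y$ integral. If $L$ is an ample line bundle on $Y$, then
$$H^i\big(\mathbf R\Gamma_{\mathfrak m}\mathbf R\Gamma(Y^+,L^{-j})\big)=0\qquad\text{for } i<d,\ j\ge1.$$
This is a case of Bhatt's vanishing theorem [Bh], in the form [B+, Corollary 3.7].

**(Q7)** If $(R,\Delta)$ is $+$-regular and $K_R+\Delta$ is $\mathbb Q$-Cartier, then $(R,\Delta)$ is klt [B+, Proposition 6.10].

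## 3. Choosing the target

We first arrange that Weil divisors can be pulled back to $S$. The idea of discarding contracted divisors while keeping purity comes from [Z].

**Lemma 3.1.** *Let $(R,\mathfrak m)\to S$ be as in Theorem B. Then $R$ is a Noetherian normal domain and $R\to S$ is pure. Moreover, there is a prime $\mathfrak q$ of $S$ such that $R\to S_{\mathfrak q}$ is local and pure, and every height one prime of $S_{\mathfrak q}$ contracts to a prime of height at most one.*

*Proof.* The ring $R$ is Noetherian. It embeds in $S$, so it is reduced. Let $a/b$ be an element of its total ring of fractions that is integral over $R$, say
$$a^n+c_1ba^{n-1}+\dots+c_nb^n=0.$$
The ring $S$ is a finite product of normal domains. In each factor this equation shows that $a$ is a multiple of $b$; if $b=0$ there, it gives $a=0$. Hence $a\in bS\cap R=bR$. So $R$ is normal, and it is a domain because it is local. By (Q3), $R\to S$ is pure.

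By (Q2), $\eta\otimes1\in E\otimes_RS$ is nonzero. Its annihilator in $S$ contains $\mathfrak mS$. Let $\mathfrak q$ be a minimal prime of this annihilator, and replace $S$ by $S_{\mathfrak q}$. Then $R\to S$ is local and pure, and $\eta\otimes1$ is killed by a power of the maximal ideal of $S$.

Now $S$ is factorial. Suppose that a height one prime $gS$ contracts to a prime $I$ of height at least two. For $j\ge1$, normality gives $\operatorname{Hom}_R(I^j,R)=R$. By (Q1), the map
$$R=\operatorname{Hom}_R(I^j,R)\longrightarrow\operatorname{Hom}_R(I^j,S)$$
is a filtered colimit of split injections, so it is pure. It factors through $g^{-j}S$, because $I^j\subset g^jS$. Thus $R\to g^{-j}S$ is pure. Equivalently, $R\to S$, $1\mapsto g^j$, is pure. So $g^j(\eta\otimes1)\ne0$ for all $j$, a contradiction. ∎

## 4. Divisorial algebras and the class group

In this section we replace $S$ by $S_{\mathfrak q}$, which does not increase its dimension. Let $\mathfrak n$ be its maximal ideal.

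There is a pullback homomorphism $\varphi^*\colon\operatorname{Div}R\to\operatorname{Div}S$. Its coefficient at a height one prime $P$ is computed by pulling back a local equation from $R_{P\cap R}$, which is a field or a discrete valuation ring. It preserves effectivity and sends $\operatorname{div}_Rr$ to $\operatorname{div}_Sr$.

Since $S$ is factorial and $\operatorname{Div}R$ is free, we can choose a homomorphism
$$\operatorname{Div}R\to\operatorname{Frac}(S)^\times,\qquad D\mapsto g_D,\qquad \operatorname{div}_Sg_D=\varphi^*D.$$
Then $g_DR(D)\subset S$ for every $D$.

Given a commutative monoid $\Lambda$ and a homomorphism $a\mapsto D_a$ from $\Lambda$ to $\operatorname{Div}R$, put
$$A_\Lambda=\bigoplus_{a\in\Lambda}R(D_a)\,t^a.$$
The next statement adapts [Z, Lemma 2.2]. It is important that $\Lambda$ need not be finitely generated.

**Proposition 4.1.** *The ring map $A_\Lambda\to S[\Lambda]$, $rt^a\mapsto g_{D_a}rt^a$, is pure.*

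*Proof.* For an $R$-module $N$, put
$$T(N)=\bigoplus_{a\in\Lambda}\operatorname{Hom}_R(R(-D_a),N).$$
This is an $A_\Lambda$-module, functorially in $N$. Explicitly, $rt^b$ sends $\psi$ of degree $a$ to the map $x\mapsto\psi(rx)$ on $R(-D_{a+b})$. Reflexivity gives $T(R)=A_\Lambda$.

The module $T(S)$ is the filtered union of the $T(N)$, where $R\subset N\subset S$ and $N$ is finitely generated over $R$. Each $T(R)\to T(N)$ splits over $A_\Lambda$, by (Q1). So $A_\Lambda\to T(S)$ is pure.

This map factors through $S[\Lambda]$ by the $A_\Lambda$-linear map
$$S[\Lambda]\to T(S),\qquad zt^a\mapsto\big(x\mapsto z\,g_{-D_a}x\big).$$
Hence $A_\Lambda\to S[\Lambda]$ is pure. ∎

**Proof of Theorem B(3).** For $\Lambda=\mathbb N^n$, the ring $S[\Lambda]$ is Noetherian, so $A_\Lambda$ is Noetherian. Graded by total degree, $A_\Lambda$ has degree zero part $R$. It is therefore finitely generated over $R$.

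The $\mathbb Z^n$-graded algebra is a quotient of the $\mathbb N^{2n}$-graded algebra for $D_1,\dots,D_n,-D_1,\dots,-D_n$, so it too is finitely generated. If $S$ is regular, then $S[\Lambda]$ is regular in both cases, and (Q5) applies. ∎

**Proof of Theorem B(1).** We apply Hilbert's finiteness argument from invariant theory to all divisors at once. Take $\Lambda=\operatorname{Div}R$ and $A=A_\Lambda$. Define $\mathfrak M=\bigoplus_D\mathfrak M_Dt^D$, where
$$\mathfrak M_D=\begin{cases}\mathfrak mR(D)&\text{if $D$ is principal,}\\ R(D)&\text{otherwise.}\end{cases}$$
A nonzero $r\in R(D)$ lies in $\mathfrak M_D$ exactly when the effective divisor $\operatorname{div}r+D$ is nonzero. So $\mathfrak M$ is a proper ideal of $A$.

Each $t^D$ is a unit of $S[\Lambda]$. Hence $\mathfrak MS[\Lambda]=JS[\Lambda]$, where $J\subset S$ is generated by all $g_Dr$ with $r\in\mathfrak M_D$. Purity shows that $J$ is proper, so $J\subset\mathfrak n$.

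Since $S$ is Noetherian, $J$ is generated by finitely many elements $g_{D_i}r_i$ with $r_i\in\mathfrak M_{D_i}$, for $1\le i\le n$. The ideals $\mathfrak M$ and $(r_1t^{D_1},\dots,r_nt^{D_n})$ then have the same extension to $S[\Lambda]$. By purity they are equal. Taking the part of degree $D$ gives
$$R(D)=\sum_{i=1}^n r_i\,R(D-D_i)\qquad\text{for every nonprincipal }D.\tag{4.1}$$

Define
$$o(D)=\min\{\operatorname{ord}_S(g_Dr):0\ne r\in R(D)\}.$$
This is a nonnegative integer, by Krull's intersection theorem. Multiply (4.1) by $g_D=g_{D_i}g_{D-D_i}$ and use $g_{D_i}r_i\in\mathfrak n$. For nonprincipal $D$ we get
$$o(D)\ge1+\min_i\,o(D-D_i).$$
By induction on $o(D)$, every divisor class is a sum of the classes $[D_1],\dots,[D_n]$, with repetitions allowed. ∎

**Proof of Theorem B(2).** If $S$ is regular, then $R$ is Cohen–Macaulay by (Q5), hence universally catenary.

Let $d=\dim R$. Choose divisors $D_1,\dots,D_\rho$ whose classes are linearly independent over $\mathbb Z$. Let $A=A_\Lambda$ for the corresponding $\Lambda=\mathbb Z^\rho$. By (3), $A$ is a finitely generated domain of transcendence degree $\rho$ over $R$.

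No $D_a$ with $a\ne0$ is principal. So, as above,
$$\mathfrak M=\mathfrak m\oplus\bigoplus_{a\ne0}R(D_a)t^a$$
is an ideal, and $A/\mathfrak M=R/\mathfrak m$. The dimension formula gives $\operatorname{ht}\mathfrak M=d+\rho$.

Again $\mathfrak MS[\Lambda]=JS[\Lambda]$ for an ideal $J$ of $S$. By Proposition 4.1,
$$0\ne H^{d+\rho}_{\mathfrak M}(A)\hookrightarrow H^{d+\rho}_{\mathfrak M}(S[\Lambda])=H_J^{d+\rho}(S)\otimes_SS[\Lambda].$$
Grothendieck vanishing gives $d+\rho\le\dim S$. ∎

## 5. Small modifications

If $\bigoplus_{n\ge0}R(nD)$ is finitely generated, then some Veronese subalgebra is generated in degree one. So, after replacing $D$ by a positive multiple, we have
$$R(D)^n=R(nD)\quad\text{for all }n\ge0.\tag{5.1}$$

**Lemma 5.1.** *Let $R$ be a Noetherian normal domain and let $D$ satisfy (5.1). Then $X=\operatorname{Proj}\bigoplus_{n\ge0}R(nD)$ is normal. The map $X\to\operatorname{Spec}R$ is an isomorphism over $R_{\mathfrak p}$ when $\operatorname{ht}\mathfrak p\le1$. If $\operatorname{ht}\mathfrak p=h\ge2$, the fibre over $\mathfrak p$ has dimension at most $h-2$ and contains no codimension one point of $X$.*

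*Proof.* The ring $A=\bigoplus_{n\ge0}R(nD)t^n$ is cut out in $\operatorname{Frac}(R)[t]$ by valuations, so it is normal. The second assertion holds because $R(D)_{\mathfrak p}$ is principal when $\operatorname{ht}\mathfrak p\le1$.

For the last assertion, localize at $\mathfrak p$. Then $A$ is isomorphic to the Rees algebra of a nonzero ideal, so $\dim A=h+1$. Choose an $R$-regular sequence $x,y$ in $\mathfrak p$. It is regular on every nonzero reflexive module, hence on $A$. Therefore $\dim A/\mathfrak pA\le h-1$, and every prime of $A$ containing $\mathfrak p$ has height at least two. Passing to $\operatorname{Proj}$ gives both claims. ∎

**Proof of Theorem B(4).** We use the generic chamber argument from the theory of Mori dream spaces [HK].

By (1), choose $\Lambda=\mathbb Z^n\to\operatorname{Div}R$ inducing a surjection onto $\operatorname{Cl}(R)$. By (3), $A_\Lambda$ has finitely many nonzero homogeneous algebra generators $r_jt^{b_j}$. Put $G_j=\operatorname{div}r_j+D_{b_j}\ge0$.

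Choose $a\in\Lambda$ such that $[D_a]$ lies in none of the finitely many proper subspaces of $\operatorname{Cl}(R)_{\mathbb Q}$ spanned by subsets of the $[G_j]$. After scaling $a$, the divisor $D_a$ satisfies (5.1). Let $X$ be the resulting scheme of Lemma 5.1. It is normal, and small over $\operatorname{Spec}R$.

The module $R(D_a)$ is generated by the monomials $s=\prod r_j^{e_j}$ with $\sum e_jb_j=a$. So the corresponding affine charts $X_s$ cover $X$. The prime divisors of $X_s$ are those of $\operatorname{Spec}R$ that do not occur in
$$\operatorname{div}s+D_a=\sum_j e_jG_j.$$
Hence $\operatorname{Cl}(X_s)$ is a quotient of $\operatorname{Cl}(R)$ in which $[G_j]=0$ whenever $e_j>0$. These classes span $\operatorname{Cl}(R)_{\mathbb Q}$, by the choice of $a$. So each $\operatorname{Cl}(X_s)$ is finite, and $X$ is $\mathbb Q$-factorial. ∎

## 6. Constructing the boundary

Call $\gamma\in R^+$ a *pure element* if the $R$-linear map $R\to R^+$, $1\mapsto\gamma$, is pure. Any divisor in $R^+$ of a pure element is pure. For $c\in R$ and $\lambda\in\mathbb Q_{\ge0}$, the element $c^\lambda\in R^+$ is defined up to a root of unity, and that ambiguity does not affect purity.

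**Theorem 6.1.** *Let $(R,\mathfrak m)$ be an excellent normal local domain with a dualizing complex and residue characteristic $p>0$. Let $0\ne c\in R$ and $\lambda\in\mathbb Q_{\ge0}$. Assume that*

* *(i) the $R$-algebra $\bigoplus_{n\ge0}R(-nK_R)$ is finitely generated;*
* *(ii) for each $0\ne s\in R$, the element $c^\lambda s^\delta$ is pure for some rational $\delta>0$.*

*Then there is a $\mathbb Q$-divisor $\Delta\ge\lambda\operatorname{div}c$ such that $K_R+\Delta\sim_{\mathbb Q}0$ and $(R,\Delta)$ is $+$-regular, hence klt.*

In characteristic zero one takes a general anti-pluricanonical section and applies Bertini's theorem on a resolution. We instead find a suitable fractional monomial in any given set of generating sections. The Koszul argument in Step 2 is of the kind used for Skoda-type and global generation theorems. Compare [HLS], and the reduction of perfectoid pure thresholds to monomials in [C+].

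*Proof.* Let $d=\dim R$. We may assume $d\ge1$.

**Setup.** Choose an effective canonical divisor $K$ and put $\omega=R(K)$. By local duality, $E=H^d_{\mathfrak m}(\omega)$ is the injective hull of the residue field. Let $\eta$ generate its socle. Since $H^d_{\mathfrak m}$ is right exact and commutes with direct sums,
$$H^d_{\mathfrak m}(\omega\otimes_RM)=E\otimes_RM$$
for every $R$-module $M$.

By (i), there is $m\ge1$ such that $-mK$ satisfies (5.1). Let $s_1,\dots,s_r$ be nonzero generators of the ideal $\mathfrak a=R(-mK)\subset R$. Let $X$ be the blowup of $\mathfrak a$. This is the scheme of Lemma 5.1 for $D=-mK$.

Choose an integer $n>r$ and put $N=mn$. Take $n$ so large and divisible that $N\lambda\in\mathbb Z$ and $c^\lambda s_1^{r/N}$ is pure; this is possible by (ii). Fix $\theta,\sigma_1,\dots,\sigma_r\in R^+$ with
$$\theta^N=c^{N\lambda},\qquad \sigma_i^N=s_i.$$
By (Q2),
$$\eta\otimes\theta\sigma_1^r\ne0\quad\text{in }H^d_{\mathfrak m}(\omega\otimes_RR^+).\tag{6.1}$$

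Let $Y$ be the normalization of $X$ in $\operatorname{Frac}(R)(\sigma_1,\dots,\sigma_r)$. It is finite over $X$, and $Y^+=X^+$. Put
$$L=(\sigma_1,\dots,\sigma_r)\mathcal O_Y\subset\mathcal O_Y.$$
Over the chart where $s_i$ generates $\mathfrak a\mathcal O_X$, each $\sigma_k/\sigma_i$ is integral, so $\sigma_i$ generates $L$. Thus $L$ is invertible. It is ample because $L^N=\mathfrak a\mathcal O_Y$.

We also write $L$ for its pullback to $X^+$, and regard its powers as subsheaves of the function field. Put
$$H^i(j)=H^i\big(\mathbf R\Gamma_{\mathfrak m}\mathbf R\Gamma(X^+,L^{-j})\big).$$

Let $u=\prod\sigma_i^{a_i}$ be any monomial of degree $n$. For $w\in\omega$ we have
$$(uw)^N=w^N\prod s_i^{a_i}\in R(NK)\,R(-NK)\subset R.$$
Therefore
$$u\,\omega\subset R^+.\tag{6.2}$$
Taking $u=\sigma_i^n$ for each $i$ shows that $\omega\subset\Gamma(X^+,L^{-n})$. Multiplication thus gives a map
$$\alpha\colon\ \omega\otimes_RR^+\longrightarrow\mathbf R\Gamma(X^+,L^{-n}).$$

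**Step 1. The map $\alpha$ induces an injection $H^d_{\mathfrak m}(\omega\otimes_RR^+)\to H^d(n)$.**

Let $C$ be the cone of $\alpha$. Its cohomology modules $H^j(C)$ vanish for $j<-1$. We bound their supports. Let $\mathfrak p$ be a prime of height $h$.

Suppose $h\le1$. Then $X$ is isomorphic to $\operatorname{Spec}R$ over $R_{\mathfrak p}$. If $w$ generates $\omega_{\mathfrak p}$ and $s_i$ generates $\mathfrak a_{\mathfrak p}$, then $(w\sigma_i^n)^m=w^ms_i$ is a unit of $R_{\mathfrak p}$. So $w$ generates $L^{-n}$ over $R_{\mathfrak p}$, and $C_{\mathfrak p}=0$.

Suppose $h\ge2$. For $j\ge1$ we have $H^j(C)=H^j(X^+,L^{-n})$. This is the cohomology of a quasi-coherent sheaf on $X$, because $X^+\to X$ is affine. The fibre of $X$ over $\mathfrak p$ has dimension at most $h-2$, by Lemma 5.1. Hence $H^j(C)_{\mathfrak p}=0$ for $j>h-2$. Indeed, such vanishing holds for coherent sheaves by the theorem on formal functions, and it passes to filtered colimits.

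So every prime in the support of $H^j(C)$ has height at least $2+\max(j,0)$. Applying Grothendieck vanishing to finitely generated submodules gives
$$H^i_{\mathfrak m}(H^j(C))=0\qquad\text{for } i>d-2-\max(j,0).$$
In particular these groups vanish when $i+j=d-1$. The hypercohomology spectral sequence gives $H^{d-1}_{\mathfrak m}(C)=0$, which proves Step 1.

**Step 2. For $j>r$, the map $(\sigma_1,\dots,\sigma_r)\colon H^d(j)\to H^d(j-1)^{\oplus r}$ is injective.**

The sections $\sigma_i$ generate $L$. Their Koszul complex therefore gives an exact sequence on $X^+$:
$$0\to F^0\to F^1\to\dots\to F^r\to0,\qquad F^k=(L^{-j+k})^{\oplus\binom rk}.$$
Every exponent $-j+k$ is negative. Write $\mathbb H^i$ for the cohomology of $\mathbf R\Gamma_{\mathfrak m}\mathbf R\Gamma(X^+,-)$. By (Q6), $\mathbb H^i(F^k)=0$ for $i<d$.

Let $Z^k=\ker(F^k\to F^{k+1})$, with $Z^{r+1}=0$. The sequences
$$0\to Z^k\to F^k\to Z^{k+1}\to0$$
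show, by descending induction on $k$, that $\mathbb H^i(Z^k)=0$ for $i<d$. In particular $\mathbb H^{d-1}(Z^2)=0$. The sequence $0\to F^0\to F^1\to Z^2\to0$ now proves Step 2.

**Step 3. There is a monomial $u=\prod\sigma_i^{a_i}$ of degree $n$ such that multiplication by $\theta u$, as a map $H^d_{\mathfrak m}(\omega)\to H^d_{\mathfrak m}(R^+)$, does not kill $\eta$.**

Let $\xi\in H^d(n)$ be the image of $\eta\otimes\theta\sigma_1^r$. It is nonzero by (6.1) and Step 1. Apply Step 2 for $j=n,n-1,\dots,r+1$. This gives a monomial $\mu$ of degree $n-r$ in the $\sigma_i$ with $\mu\xi\ne0$ in $H^d(r)$.

Put $u=\mu\sigma_1^r$, which has degree $n$. The class $\mu\xi$ is the image of $\eta$ under the map induced by
$$\omega\to\Gamma(X^+,L^{-r}),\qquad w\mapsto\theta uw.$$
By (6.2), this map has image in $R^+$. Also $R^+\subset\Gamma(X^+,L^{-r})$, because $L\subset\mathcal O_{X^+}$. So the map factors through $R^+$, and the image of $\eta$ in $H^d_{\mathfrak m}(R^+)$ is nonzero.

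**Step 4. The boundary.** Define
$$\Delta=\lambda\operatorname{div}c+\sum_{i=1}^r\frac{a_i}{N}\,(\operatorname{div}s_i-mK).$$
Each $\operatorname{div}s_i-mK$ is effective, so $\Delta\ge\lambda\operatorname{div}c$. Since $m\sum a_i=N$,
$$K+\Delta=\frac1N\operatorname{div}\Big(c^{N\lambda}\prod s_i^{a_i}\Big)=\frac1N\operatorname{div}\big((\theta u)^N\big).$$
Thus $K+\Delta\sim_{\mathbb Q}0$.

Let $R'\subset R^+$ be a normal domain finite over $R$, and let $\pi$ be the induced map of spectra. We must split $R\to M:=R'(\lfloor\pi^*\Delta\rfloor)$. Enlarging $R'$ enlarges $M$, so we may assume $\theta u\in R'$. Then $\operatorname{div}_{R'}(\theta u)=\pi^*(K+\Delta)$. For nonzero $w\in\omega$ and $z\in M$,
$$\operatorname{div}_{R'}(\theta uwz)=\pi^*(K+\operatorname{div}w)+(\pi^*\Delta+\operatorname{div}z)\ge0.$$
So $\theta uwz\in R'$. Consequently the map $\theta u\colon\omega\to R^+$ factors as
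$$\omega\xrightarrow{\ w\mapsto w\otimes1\ }\omega\otimes_RM\xrightarrow{\ w\otimes z\mapsto\theta uwz\ }R^+.$$
By Step 3, $\eta\otimes1\ne0$ in $H^d_{\mathfrak m}(\omega\otimes_RM)=E\otimes_RM$. By (Q2), $R\to M$ is pure. It splits by (Q1), since $M$ is finitely generated.

Thus $(R,\Delta)$ is $+$-regular, and it is klt by (Q7). ∎

## 7. Proof of Theorem A

It remains to verify condition (ii). We use the standard flatness argument for big Cohen–Macaulay algebras.

**Lemma 7.1.** *Let $R\to(S,\mathfrak n)$ be pure, with $S$ a regular local ring. If $\gamma\in R^+$ satisfies $\gamma^N\in R$ and $\operatorname{ord}_S(\gamma^N)<N$, then $\gamma$ is a pure element.*

*Proof.* We may replace $S$ by its completion. Extend $R\subset S$ to an embedding $R^+\subset S^+$. Let $R'\subset R^+$ be any finite $R$-subalgebra containing $\gamma$. Then $S[R']$ is a complete local domain, finite over $S$. By (Q4), it has a balanced big Cohen–Macaulay algebra $B$, and $B$ is faithfully flat over $S$.

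If $\gamma\in\mathfrak nB$, then $\gamma^N\in\mathfrak n^NB\cap S=\mathfrak n^N$, contrary to the hypothesis. So $\gamma$ is nonzero in $B/\mathfrak nB$. By flatness, the socle inclusion $S/\mathfrak n\subset E_S$ induces an injection $B/\mathfrak nB\to E_S\otimes_SB$. By (Q2), the map $S\to B$, $1\mapsto\gamma$, is pure.

Hence $R\to B$, $1\mapsto\gamma$, is pure. It factors through $R'$, so $R\to R'$, $1\mapsto\gamma$, is pure. Now take the union over all $R'$. ∎

**Proof of Theorem A.** By Lemma 3.1, $R$ is a normal domain and $R\to S$ is pure. If $S$ is not local, replace it by the localization in that lemma. For the first assertion of the theorem, take $c=1$ and $\lambda=0$.

Condition (i) of Theorem 6.1 holds by Theorem B(3). For (ii), let $0\ne s\in R$. Choose a rational $\delta>0$ with
$$\lambda\operatorname{ord}_S(c)+\delta\operatorname{ord}_S(s)<1.$$
Since $\operatorname{ord}_S$ is a valuation, Lemma 7.1 shows that $c^\lambda s^\delta$ is pure. Theorem 6.1 now gives $\Delta$. ∎

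The criterion also applies to some singular targets.

**Corollary 7.2.** *Let $R\to S$ be a pure map of Noetherian normal local domains of residue characteristic $p>0$, with $R$ excellent and admitting a dualizing complex. Suppose that $S$ is $\mathbb Q$-factorial. Suppose also that for each $0\ne s\in S$, some root $s^{1/N}$ is a pure element of $S^+$. Then $R$ has a boundary $\Delta\ge0$ such that $(R,\Delta)$ is $+$-regular and klt.*

*Proof.* By [Z, Lemma 2.7 and the paragraph following it], if $R\to S$ is a pure map of Noetherian normal domains and $S$ is $\mathbb Q$-factorial, then $\bigoplus_{n\ge0}R(nD)$ is finitely generated for every Weil divisor $D$. This gives (i).

Let $0\ne s\in R$. For some $N$, the composite $R\to S\to S^+$, $1\mapsto s^{1/N}$, is pure. It factors through $R^+$, which gives (ii) with $c=1$ and $\lambda=0$. Apply Theorem 6.1. ∎
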